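\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ric}{{\rm Ricci}}
\newcommand{\tr}{{\rm tr}}
\renewcommand{\H}{{\mathrm H}}
\newcommand{\II}{{\rm II}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\rcdkn}{{\rm RCD}^*(K,N)}
\newcommand{\LC}{{\rm LC}^1}
\newcommand{\UV}{{\rm UV}^1}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Topological types of $\rcdkn$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
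We prove that a compact metrizable space with the disjoint discs property is homeomorphic to a Ricci limit space, or to an $\rcdkn$ space, if and only if it is connected, finite dimensional and locally $1$-connected. In particular, these three conditions characterize the compact spaces $Y$ for which $Y\times[0,1]^5$ is homeomorphic to a Ricci limit space.
\end{abstract}

\textbf{Keywords}: curvature-dimension condition, $N$-Ricci tensor, Ricci limit space, essential dimension, controlled topology, Menger compactum.

\tableofcontents

\section{Introduction}

Consider an $n$-dimensional Riemannian manifold $(W,g)$ with the measure $\mm=e^{-V}{\rm vol}_g$ and the operator $L=\Delta-\la\nabla V,\nabla\cdot\ra$. For $N>n$ the Bochner formula reads
\begin{equation}\label{bochner}
\Gamma_2(f)=|\H_f|^2_{\rm HS}+\frac{(\tr\H_f-Lf)^2}{N-n}+\Ric_N(\nabla f,\nabla f),
\end{equation}
where $\H$ denotes the Hessian and
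\[
\Ric_N=\Ric_N(g,V):=\Ric+\H_V-\frac{\d V\otimes \d V}{N-n}.
\]
Using the calculus of Gigli \cite{G}, Han \cite{H1} gave a meaning to \eqref{bochner} on $\rcdkn$ spaces. There $n$ is the dimension of the tangent module, which is constant by \cite{BS} and is called the essential dimension. Han showed that $n\le N$, and that $\tr\H_f=Lf$ if $n=N$.

The case $n=N$ turned out to be topologically restrictive. Such a space is non-collapsed \cite{Ho,BGHZ}, and an open dense subset of it is a topological $n$-manifold \cite{CC,KM}. For $N>n$ much less is known. The space is connected and finite dimensional, and Wang \cite{W} proved that it is locally $1$-connected, or $\LC$: small loops bound small discs. This leaves three basic questions.
\begin{itemize}
\item[1)] Which compact spaces carry an $\rcdkn$ structure? Are there restrictions other than these?
\item[2)] Can topology distinguish $\rcdkn$ spaces from Ricci limit spaces, if collapsing is allowed?
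\item[3)] Does the topology determine the number $n$ in \eqref{bochner}?
\end{itemize}

Earlier work on 1) concerns the existence of manifold points, see \cite[Open Problem 3.4]{N}. Bru\`e and Deng \cite{BD} proved that spaces of essential dimension two are surfaces. Hupp, Naber and Wang \cite{HNW} constructed Ricci limit spaces without manifold points, by blowing up a dense set of points of a $4$-manifold. Zhou \cite{Z1} did the same for every $n\ge3$ by removing a dense family of balls, and gave further examples in \cite{Z2}.

\bigskip

In this paper we answer the three questions for spaces with the disjoint discs property. This is the general position condition that two singular $2$-discs can be made disjoint by arbitrarily small perturbations. Our main result, Theorem \ref{th-class}, is a converse to the theorem of Wang:
\begin{quote}
\emph{A compact metrizable space with the disjoint discs property is homeomorphic to a Ricci limit space if and only if it is homeomorphic to an $\rcdkn$ space, and this happens if and only if it is connected, finite dimensional and $\LC$. One can take $K>0$ if and only if, in addition, the fundamental group is finite.}
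\end{quote}
Every product $Y\times[0,1]^5$ has the disjoint discs property. So, up to multiplication by a $5$-cube, we obtain a complete description of the homeomorphism types of compact $\rcdkn$ spaces, and all of them occur among Ricci limit spaces. The theorem also applies directly to all closed topological manifolds of dimension at least five, triangulable or not, and to the Menger compacta of dimension at least two. Each of these spaces carries structures of every large essential dimension $n$, with $N-n>0$ as small as we wish.

Some hypothesis like the disjoint discs property is necessary: a tripod carries no $\rcdkn$ structure, since geodesics do not branch \cite{D}. We also stress that our statements are topological. We do not decide whether every $\rcdkn$ space is \emph{isometric} to a Ricci limit space.

The proof has two parts. In Section 3 we show that any handle of index at least three can be removed from a weighted manifold with convex boundary, keeping the bound $\Ric_N>K$ and almost keeping distances and measure. The model in the normal directions is a slowly varying cone of the kind used at isolated points in \cite{HNW,Z1}; see also \cite{RT} for surgery along round totally geodesic spheres when $N=\infty$. Along a general submanifold there are error terms in all directions. We absorb them with the transformation rule of $\Ric_N$ under time change, due to Sturm and Han (see \cite{HS}).

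In Section 4 we show that the given space is homeomorphic to what remains of a manifold after infinitely many such removals. We use controlled handle trading as in Quinn \cite{Q}, and the theory of ${\rm UV}^k$ maps, which goes back to \v Cernavskii, Bestvina, Walsh and Wilson. In particular we extend the case $k=1$ of a theorem of Bryant, Ferry and Mio \cite{BFM} from Euclidean neighbourhood retracts to $\LC$ spaces, for high dimensional manifold targets. Related maps were used by Ferry and Okun \cite{FO} to construct Gromov-Hausdorff limits without curvature bounds. Section 5 combines the two parts.

\section{Preliminaries}

Metric measure spaces are compact and have a finite measure of full support, and $N<\infty$. In this setting $\rcdkn$ and ${\rm RCD}(K,N)$ are the same condition \cite{CM}. A \emph{Ricci limit space} is a measured Gromov-Hausdorff (mGH) limit of closed Riemannian manifolds of fixed dimension with a common lower Ricci bound, the volumes being rescaled by constants. Polyhedra are compact, $\dim$ is the covering dimension, and $I=[0,1]$. A map between path connected spaces is \emph{$2$-connected} if it is bijective on $\pi_1$ and surjective on $\pi_2$.

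\begin{definition}
A compact metric space $X$ is $\LC$ if for every $\eps>0$ there is $\delta>0$ such that, for $j=0,1$, every map $S^j\to X$ of diameter less than $\delta$ extends to a map $D^{j+1}\to X$ of diameter less than $\eps$. It has the \emph{disjoint discs property} if any two maps $D^2\to X$ can be uniformly approximated by maps with disjoint images.
\end{definition}

Both properties are topological. We use the following known results. The second fundamental form $\II$ of a boundary is taken with respect to the outer normal $\nu$.

\begin{proposition}\label{known}
\begin{itemize}
\item[(a)] An $\rcdkn$ space is geodesic and has Hausdorff dimension, hence covering dimension, at most $N$ \cite{S}. It is $\LC$ \cite{W}. If $K>0$, its fundamental group is finite \cite{MW,W}.
\item[(b)] The class of $\rcdkn$ spaces is closed under mGH convergence \cite{EKS}, and the essential dimension is lower semicontinuous on it \cite{Ki}.
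\item[(c)] A compact connected weighted manifold with $\Ric_N\ge Kg$ and $\II\ge0$ is an $\rcdkn$ space \cite{H2}.
\end{itemize}
\end{proposition}

\begin{definition}
Fix $K\in\R$ and $N>n$. A compact connected weighted $n$-manifold $(W,g,V)$, possibly with boundary, is \emph{admissible} if $\Ric_N>Kg$ and $\II>0$. Let $\d$ and $\mm$ be its length distance and its measure. A weighted manifold $(W',g',V')$ with $W'\subset W$ is \emph{$\eta$-close} to it if $W'$ is $\eta$-dense in $(W,\d)$, $|\d'-\d|\le\eta$ on $W'\times W'$, and $\|\mm'-\mm\|_{\rm TV}\le\eta$.
\end{definition}

\begin{lemma}[Time change, cf.\ \cite{HS}]\label{time}
Let $n<N_0<N$. There is $\Lambda=\Lambda(n,N_0,N)>0$ with the following property. For a smooth function $u>0$ put $w=\Lambda^{-1}\log u$, $g'=e^{2w}g$ and $V'=V+(n-2)w$. Then $\mm'=e^{2w}\mm$ and
\[
\Ric_N(g',V')\ge \Ric_{N_0}(g,V)-\frac{Lu}{\Lambda u}\,g,\qquad
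\II'=e^w\Big(\II+\frac{\partial_\nu u}{\Lambda u}\,g\Big).
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a $g$-unit vector, $p=\d V(\xi)$ and $t=\d w(\xi)$. By the formulas for a conformal change, the value of $\Ric_N(g',V')-\Ric_{N_0}(g,V)$ at $(\xi,\xi)$ is
\[
-Lw+\frac{p^2}{N_0-n}-2pt-(n-2)t^2-\frac{(p+(n-2)t)^2}{N-n}.
\]
The coefficient of $p^2$ is positive. So for a suitable $\Lambda$ this is at least $-Lw-\Lambda|\d w|^2=-Lu/(\Lambda u)$. The other two identities are standard.
\end{proof}

We turn to the topological vocabulary.

\begin{definition}[Soft maps]
A map $f:Y\to Z$ of compact metric spaces is \emph{$\delta$-soft} if the following holds. Whenever $(P,Q)$ is a polyhedral pair with $\dim P\le2$, and $\alpha:P\to Z$, $\gamma:Q\to Y$ satisfy $f\gamma=\alpha|_Q$, there is an extension $\bar\gamma:P\to Y$ of $\gamma$ such that $f\bar\gamma$ is $\delta$-close to $\alpha$. The map is $\UV$ if it is $\delta$-soft for every $\delta>0$.
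\end{definition}

A $\UV$ map is surjective. We record two elementary remarks.
\begin{itemize}
\item[(S1)] If $f$ is $\delta$-soft and $f'$ is $\delta'$-soft, with $\delta'$ small enough in terms of $f$ and $\delta$, then $ff'$ is $2\delta$-soft. In particular, compositions of $\UV$ maps are $\UV$.
\item[(S2)] In checking softness we may assume $\dim Q\le1$, by replacing $P$ with the closure of $P\setminus Q$. We may also first deform $\gamma$ by a homotopy whose tracks have $f$-images of diameter less than $\theta$. This increases the error by at most $2\theta$, by homotopy extension in a thin neighbourhood of $Q$.
\end{itemize}

\begin{definition}[Controlled sequences]
Let $Z_i$ be a sequence of spaces with \emph{control maps} $c_i:Z_i\to E$ to a fixed metric space. A sequence of subsets of $Z_i$, or of maps into $Z_i$, is \emph{small} if the diameters of their images in $E$ tend to zero.

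The sequence $Z_i$ is \emph{finely simply connected} if, for $j=0,1$, every small sequence of maps $S^j\to Z_i$ extends, for large $i$, to a small sequence of maps $D^{j+1}\to Z_i$.

A sequence of maps $f_i:Y_i\to Z_i$ is \emph{finely $2$-connected} if the following holds for $j=0,1,2$. Given a small sequence $\alpha_i:D^j\to Z_i$ and maps $\gamma_i:\partial D^j\to Y_i$ with $f_i\gamma_i=\alpha_i|_{\partial D^j}$, there are, for large $i$, extensions $\bar\gamma_i:D^j\to Y_i$ and small homotopies rel $\partial D^j$ from $f_i\bar\gamma_i$ to $\alpha_i$.
\end{definition}

These conditions concern all sequences, so they hold uniformly for uniformly small families of spheres or discs. If $E$ is a point and the sequence is constant, the last condition is ordinary $2$-connectedness.

\begin{lemma}\label{lift}
Let $Z_i$ be finely simply connected, and let $c_i(Z_i)$ converge to a compact set $Z\subset E$ in the Hausdorff distance. Let $(P_i,Q_i)$ be polyhedral pairs of dimension at most $2$. Suppose that $\alpha_i:P_i\to E$ and $\gamma_i:Q_i\to Z_i$ satisfy ${\rm dist}(\alpha_i,Z)\to0$ and ${\rm dist}(c_i\gamma_i,\alpha_i|_{Q_i})\to0$ uniformly. Then for large $i$ there are extensions $\bar\gamma_i:P_i\to Z_i$ with ${\rm dist}(c_i\bar\gamma_i,\alpha_i)\to0$ uniformly.
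\end{lemma}

\begin{proof}
Triangulate $(P_i,Q_i)$ so that the $\alpha_i$-images of the simplices have diameter less than $1/i$. Send each vertex $v\notin Q_i$ to a point whose $c_i$-image is close to $\alpha_i(v)$. Then fill in the remaining edges, and afterwards the remaining triangles, by small discs.
\end{proof}

Applied to a constant sequence, the lemma gives the following facts about an $\LC$ space $Z$, with bounds that depend only on $Z$.
\begin{itemize}
\item[(S3)] If $\dim P\le 2$ and $\alpha:P\to Z$, then every map close to $\alpha|_Q$ extends to a map close to $\alpha$. Hence close maps from a graph to $Z$ are joined by a homotopy with short tracks, relative to any subgraph on which they agree. Moreover, given $\theta>0$, every map into $Z$ sufficiently close to a $\delta$-soft map is $(\delta+\theta)$-soft.
\end{itemize}

Handles are always attached in order of increasing index, handles of the same index are disjoint, and corners are rounded. Subpolyhedra of a smooth manifold refer to a smooth triangulation.

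\section{$N$-Ricci tensor and removal of handles}

In this section we prove that handles of index at least three can be removed from an admissible manifold. Fix a smooth function $\zeta:\R\to I$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We begin with the model in the directions normal to the cocore.

\begin{lemma}\label{model}
Let $k\ge3$ and $q>0$. There is $C_0>0$ such that for every sufficiently small $\alpha>0$ one can find $0<r_0<r_1<\frac12$ and smooth functions $a>0$, $v$, $U$ on $[r_0,\infty)$ with the following properties, relative to the metric $h=\d r^2+a^2g_{S^{k-1}}$ and the weight $v$.
\begin{itemize}
\item[(i)] $a=r$ and $v=0$ for $r\ge2$, and $a'<0$ on $[r_0,r_1]$.
\item[(ii)] $\Ric_{k+q}(h,v)\ge-C_0\alpha\,\chi_{[1,2]}(r)\,h$.
\item[(iii)] $0<U<3$, $U'<0$ and $LU<0$. Moreover $U=r^{-1/2}$ for $r\ge1$, and $LU\le-\frac1{50}$ on $[1,2]$.
\end{itemize}
\end{lemma}

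\begin{proof}
Put $v=-\alpha\zeta(r)\log r$, and $a=(1-\alpha\zeta(r))r$ for $r\ge\frac12$. On $[1,2]$ these are $O(\alpha)$-close in $C^2$ to the Euclidean data, so (ii) holds for $r\ge1$.

For $r\le\frac12$ we prescribe $b:=ra'/a$. Let $\theta=\alpha/(10k)$. As $r$ decreases, let $b$ increase from $1$ to $1+\theta$, remain there for a while, decrease to $-\theta$, and remain there on an interval $[r_0,r_1]$ with $r_1=2r_0$. We do this with $|rb'|\le\theta$. During the first two stages $a/r$ decreases. During the last two it grows at most by a factor independent of the length of the second stage. Taking that stage long enough, we have $a\le(1-\alpha)r$ on $[r_0,1]$.

On this interval $r^2a''/a=b^2-b+rb'\le3\theta$. The radial and spherical eigenvalues of $r^2\Ric_{k+q}$ are therefore
\begin{align*}
-(k-1)\frac{r^2a''}a+\alpha-\frac{\alpha^2}q&\ \ge\ \alpha-\frac{\alpha^2}q-3k\theta>0,\\
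-\frac{r^2a''}a+(k-2)\Big(\frac{r^2}{a^2}-b^2\Big)-\alpha b&\ \ge\ -3\theta+(2\alpha-3\theta)-\alpha(1+\theta)>0.
\end{align*}
This proves (i) and (ii).

Put $U=r^{-1/2}$ for $r\ge\frac12$. In $\R^k$ we have $\Delta r^{-1/2}\le-\frac14r^{-5/2}$ because $k\ge3$, so (iii) holds for $r\ge\frac12$ if $\alpha$ is small. With $J=a^{k-1}e^{-v}$ and $\Phi=-JU'$ we have $LU=-\Phi'/J$. Continue $\Phi$ to $[r_0,\frac12]$ with $\Phi>0$ and $\Phi'>0$, so small outside a short interval that $\int_{r_0}^{1/2}\Phi/J\le1$. This defines $U$.
\end{proof}

\begin{theorem}\label{th-drill}
Let $(W,g,V)$ be admissible, and suppose that $W$ is obtained from $W^-$ by attaching a handle of index $k\ge3$. Let $O$ be a neighbourhood of the handle and let $\eta>0$. Then there are a smooth embedding $e:W^-\to W$, equal to the inclusion outside $O$, and an admissible structure on $e(W^-)$, with the same $K$ and $N$, which is $\eta$-close to $(W,g,V)$.
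\end{theorem}

\begin{proof}
Choose $N_0\in(n,N)$ and $\sigma>0$ with $\Ric_{N_0}\ge(K+2\sigma)g$ and $\II\ge\sigma g$. Let $\Lambda$ be given by Lemma \ref{time}, and use Lemma \ref{model} with $q=N_0-n$. We shall choose $\alpha$ small, then a constant $B$ large, and then a scale $\eps$ small.

\emph{Step 1: coordinates.} Let $S\cong D^{n-k}$ be the cocore. After an isotopy supported in $O$, it meets $\partial W$ orthogonally. Extend an orthonormal normal frame of $S$ to vector fields $E_1,\dots,E_k$ tangent to $\partial W$. The time one flow of $\sum y_jE_j$ from $x\in S$ gives coordinates $(x,y)$ on a tube $S\times\{|y|<3\rho\}\subset O$. In them $\partial W=\{x\in\partial S\}$, and $g=g_S+|\d y|^2$ along $y=0$. For small $\rho$ we get
\begin{equation}\label{outer}
L|y|^{-1/2}<0\quad\text{for }0<|y|\le2\rho,\qquad
\partial_\nu|y|=O(|y|)\quad\text{on }\partial W.
\end{equation}

\emph{Step 2: insertion of the model.} Put $r=|y|/\eps$ and, for $r\ge r_0$,
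\[
g_\eps=g+\eps^2\big(a(r)^2-r^2\big)g_{S^{k-1}},\qquad V_\eps=V+v(r).
\]
These agree with $g$ and $V$ for $r\ge2$. Let $\lambda$ be a smooth convex function which vanishes exactly on $(-\infty,0]$ and has $\lambda(1)=1$. Let $s(x)$ be the distance from $\partial S$ in $S$, and put
\[
F=\lambda\Big(1-\frac s\eps\Big)+\lambda\Big(\frac{r_1-r}{r_1-r_0}\Big).
\]
The first term is omitted if $k=n$. Let $W_\eps$ be obtained from $W$ by deleting the part $\{F>1\}$ of the tube, which lies in $\{r<r_1\}$. This is the complement of an open tubular neighbourhood of the cocore, with the corner rounded. Hence $W_\eps=e(W^-)$ for an embedding $e$ as in the statement. Inside the tube, $\partial W_\eps=\{F=1\}$.

Around any point with $r\le3$, rescale the coordinates by $\eps^{-1}$. Then $(\eps^{-2}g_\eps,V_\eps)$ is $O(\eps)$-close in $C^2$, up to an additive constant in the weight, to the product of $\R^{n-k}$ with $(h,v)$. Likewise $F$ is $O(\eps)$-close in $C^2$ to a function $F_0$ in which $s/\eps$ is replaced by an affine function of unit gradient on $\R^{n-k}$.

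The function $F_0$ is convex on the product. This is clear for the first term. The second term $\mu(r)$ has Hessian $\mu''\d r^2+\mu'aa'g_{S^{k-1}}$, which is nonnegative because $\mu'\le0$, and $a'<0$ wherever $\mu'\ne0$. Moreover $\la\nabla U,\nabla F_0\ra=U'\mu'\ge0$, and $|\nabla F_0|$ is bounded away from zero on $\{F_0=1\}$. Scaling back, we obtain on $\{r\le3\}$
\begin{gather}
\Ric_{N_0}(g_\eps,V_\eps)\ge-\Big(\frac{C_0\alpha}{\eps^2}\chi_{[1,2]}(r)+\frac C\eps\Big)g_\eps,\qquad
L_\eps\big(U(r)\big)\le\frac{(LU)(r)}{\eps^2}+\frac C\eps,\label{inner}\\
\II\ge-Cg_\eps,\qquad \partial_\nu\big(U(r)\big)\ge-C,\qquad \eps\,\partial_\nu F\ge\frac1C\qquad\text{on }\partial W_\eps.\label{bdry}
\end{gather}
Here $L_\eps$ is the operator of $(g_\eps,V_\eps)$, $LU$ is computed in the model, and $C$ depends on $\alpha$ but not on $\eps$.

\emph{Step 3: time change.} Define on $W_\eps$
\[
u=1+100\Lambda C_0\alpha\,\zeta\big(|y|/\rho\big)U(r)+B\eps\,\zeta(r-1)(F-1).
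\]
Then $|u-1|\le300\Lambda C_0\alpha+B\eps$, which is as small as we wish, and in particular less than $\frac12$. Let $(g',V')$ be the time change of $(g_\eps,V_\eps)$ by $u$. We check that it is admissible.

On $\{r\le3\}$ the last term of $u$ contributes $O(B/\eps)$ to $L_\eps u$. By Lemma \ref{time} and \eqref{inner},
\[
\Ric_N(g',V')\ge\Big[\frac{C_0\alpha}{\eps^2}\Big(\frac{200}3|LU|-\chi_{[1,2]}\Big)-O\Big(\frac{1+B}\eps\Big)\Big]g_\eps .
\]
By Lemma \ref{model}(iii), the function $\frac{200}3|LU|-\chi_{[1,2]}$ has a positive lower bound on $[r_0,3]$. So $\Ric_N(g',V')>Kg'$ there for small $\eps$. On the rest of $W_\eps$ we have $U(r)=\sqrt\eps\,|y|^{-1/2}$, and \eqref{outer} gives $Lu\le O(\sqrt\eps)$. Hence $\Ric_N(g',V')\ge(K+\sigma)g>Kg'$, as $u$ is close to $1$.

On $\partial W_\eps$ the normal derivative of the last term of $u$ is $B\eps\,\zeta(r-1)\partial_\nu F\ge0$. Where $r\le2$, \eqref{bdry} and Lemma \ref{time} give $\II'>0$ if $B$ is large, independently of $\eps$. On the rest of the boundary $\II\ge\sigma g$. There, by \eqref{outer} and $U=r^{-1/2}\le1$, the normal derivative of the middle term of $u$ is $O(\alpha)$, with a constant independent of $\alpha$ and $\eps$. So $\II'>0$ if $\alpha$ was chosen small.

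\emph{Step 4: closeness.} Since $u$ is uniformly close to $1$, it suffices to consider $(g_\eps,V_\eps)$ as $\eps\to0$. Clearly $W_\eps$ becomes dense and $\mm_\eps\to\mm$ in total variation.

Consider the radial map $(W_\eps,g_\eps)\to(W,g)$ which projects $\{|y|\le2\eps\}$ to $S$, stretches $2\eps\le|y|\le\sqrt\eps$ affinely onto $0\le|y|\le\sqrt\eps$, and is the identity elsewhere. It is $(1+o(1))$-Lipschitz and moves points by $o(1)$. Thus $\d\le(1+o(1))\d_\eps+o(1)$. Conversely, fix a small $\tau>0$. Curves can be moved off $S$ with an arbitrarily small increase of length, so $\limsup\d_\eps\le\d$ uniformly on the compact set $W\setminus\{|y|<\tau\}$. Every other point of $W_\eps$ is joined to this set by a radial segment of length at most $2\tau$. Hence $\sup|\d_\eps-\d|\to0$.
\end{proof}

Next we approximate admissible manifolds by closed manifolds without weight. The use of a small warped sphere is classical, see \cite{SY,L}.

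\begin{lemma}\label{close}
If $N\le n+2$, every admissible $n$-manifold is an mGH limit of closed $(n+2)$-manifolds with $\Ric>K$.
\end{lemma}

\begin{proof}
The inequality $\Ric_{n+2}>Kg$ says that $\phi=e^{-V/2}$ is a solution of
\begin{equation}\label{super}
\psi\,(\Ric-Kg)-2\H_\psi>0 .
\end{equation}
Let $s$ be the distance from $\partial W$ and $\varrho=s-s^2$. Since $\II>0$, we have $\H_\varrho\le-cg$ near $\partial W$ for some $c>0$. So $\sqrt\varrho$ also solves \eqref{super} for small $s>0$. Let $\mu$ be a smooth, concave, nondecreasing, $1$-homogeneous function on $(0,\infty)^2$ with $\mu(p_1,p_2)=\min\{p_1,p_2\}$ for $p_1/p_2\notin[\frac12,2]$. For large $T$ put $\psi=\mu(\phi,T\sqrt\varrho)$ near $\partial W$ and $\psi=\phi$ elsewhere. By concavity and Euler's identity, $\psi$ solves \eqref{super} in the interior of $W$. Consider the hypersurface
\[
M_\tau=\{(x,\xi)\in W\times\R^3:\ |\xi|=\tau\psi(x)\}.
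\]

Near $\partial W$ it is the regular zero set of $G=t^{-2}|\xi|^2-\varrho$, where $t=\tau T$. So it is a closed smooth manifold. In that region $t^2|\nabla G|^2\le4\varrho+t^2$. For small $t$ all principal curvatures are at least $c/|\nabla G|$, and two of them equal $2/(t^2|\nabla G|)$. The Gauss equation gives $\Ric\ge2c/(4\varrho+t^2)-C$, where $C$ depends only on $g$. This exceeds $K$ over $\{s\le s_0\}$ if $s_0$ and $\tau$ are small.

Over $\{s\ge s_0\}$ the metric is the warped product $g+\tau^2\d\psi^2+\tau^2\psi^2g_{S^2}$. As $\tau\to0$, its horizontal Ricci curvature tends to $\Ric-2\H_\psi/\psi>Kg$, the vertical one tends to $+\infty$, and the mixed terms vanish.

As $\tau\to0$, the manifolds $M_\tau$, with volumes divided by $4\pi\tau^2$, converge to $(W,\d,\psi^2{\rm vol}_g)$. Finally let $T\to\infty$.
\end{proof}

\section{$\UV$ maps onto manifolds}

In this section $X$ is a compact, connected, finite dimensional $\LC$ space with the disjoint discs property, embedded in a Euclidean space $E_0$, and
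\[
n\ge\max\{2\dim X+1,\,8\}.
\]
We first approximate $X$ by polyhedra.

\begin{lemma}\label{nerve}
There are triangulable finite cell complexes $P_i$ of dimension at most $\max\{\dim X,3\}$, with $2$-skeleta $A_i$, control maps $c_i:P_i\to E_0$, and maps $\kappa_i:X\to P_i$ and $\beta_i:A_i\to X$, such that:
\begin{itemize}
\item[(i)] the cells are small, $c_i\kappa_i\to{\rm id}_X$ and $|\beta_i-c_i|\to0$ uniformly, and $\kappa_i\beta_i$ is homotopic to the inclusion by a homotopy with small tracks;
\item[(ii)] $\beta_i$ is $\delta_i$-soft, where $\delta_i\to0$;
\item[(iii)] the sequence $\kappa_i$ is finely $2$-connected, and $\kappa_i$ is $2$-connected for large $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an open cover of $X$ of mesh less than $1/i$ and multiplicity at most $\dim X+1$, with no proper subcover. Let $\kappa_i$ be a partition of unity map to its nerve. For each vertex $v$ there is a point $x_v$ with $\kappa_i(x_v)=v$. Put $c_i(v)=\beta_i(v)=x_v$. Extend $c_i$ affinely, and extend $\beta_i$ to the $2$-skeleton by small discs, using that $X$ is $\LC$.

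For each edge $\ell$, attach a $2$-cell along the small loop formed by $\ell$ and $\kappa_i\beta_i(\ell)$. Extend $c_i$ over it by coning, and $\beta_i$ by a small disc. Now $\kappa_i\beta_i$ is homotopic to the inclusion on the $1$-skeleton. For each $2$-cell, old or new, the obstruction to extending this homotopy is a small $2$-sphere. Attach a $3$-cell along it, and extend $c_i$ by coning. In both cases the attaching maps are first replaced by piecewise linear cellular approximations. This gives (i).

By (i) and cellular approximation, a small sphere of dimension at most $2$ in $P_i$ is joined by a small homotopy to the $\kappa_i$-image of a small sphere in $X$. Hence $P_i$, and then also $A_i$, is finely simply connected. So (ii) follows from Lemma \ref{lift}.

For (iii), let $\alpha_i$ be a small $j$-disc with boundary $\kappa_i\gamma_i$. The case $j=0$ is clear. For $j=1,2$ extend $\gamma_i$ to a small disc $\bar\gamma_i$ in $X$. Then $\alpha_i$ and $\kappa_i\bar\gamma_i$ form a small $j$-sphere in $P_i$. If $j=1$, it bounds a small disc. If $j=2$, it comes from a small sphere in $X$, which we add to $\bar\gamma_i$ along a short path. The choice of path is immaterial because $P_i$ is finely simply connected.

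Finally, (i) shows that $\kappa_i$ is onto on $\pi_1$ and $\pi_2$. If $\kappa_i\gamma$ bounds a disc, push the disc into $A_i$ and apply $\beta_i$. This contracts a loop close to $\gamma$, so $\gamma$ is contractible by (S3).
\end{proof}

The next lemma is a case of controlled handle trading \cite{Q}. We include the argument, which in our range of dimensions needs only general position.

\begin{lemma}\label{trade}
Let $W_i$ be compact $n$-manifolds with control maps. Let $\Pi_i\subset{\rm int}\,W_i$ be subpolyhedra of dimension at most $n-4$ whose inclusions are finely $2$-connected. Then for large $i$ there is a smooth regular neighbourhood $R_i$ of $\Pi_i$ such that:
\begin{itemize}
\item[(i)] $R_i$ is the mapping cylinder of a map $\partial R_i\to\Pi_i$, and the rays of this cylinder are small;
\item[(ii)] $W_i$ is obtained from $R_i$ by attaching small handles of index at least $3$.
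\end{itemize}
\end{lemma}

\begin{proof}
We omit the index $i$. A fine triangulation gives $R$ as in (i), and a decomposition of $W$ on $R$ into small handles. Let $W^j$ be the union of $R$ and the handles of index at most $j$. Suppose that $j\le2$ and that there are no handles of index less than $j$. We eliminate those of index $j$.

For each $j$-handle $h$ take a parallel copy of its core in $\partial W^j$. By hypothesis there is a small disc in $R$ with the same boundary, such that the two discs form a $j$-sphere $\Sigma_h$ with a small null-homotopy in $W$. By general position the second disc misses $\Pi$, so it can be slid along the rays into $\partial R$. There it can be moved off the attaching spheres, and then off the attaching regions, of the $j$-handles. Since $2j<n-1$, we may assume that the $\Sigma_h$ are disjointly embedded in $\partial W^j$ and miss the attaching spheres of the $(j+1)$-handles. After thinning those handles, $\Sigma_h\subset\partial W^j\cap\partial W^{j+1}$. The sphere $\Sigma_h$ crosses the belt sphere of $h$ once, and misses the belt spheres of the other $j$-handles.

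The null-homotopy has dimension $j+1\le3$. Generically it misses the cocores of the handles of index greater than $j+1$, so it can be pushed into $W^{j+1}$, one index at a time. It also misses the cores of the $(j+1)$-handles and $j$-handles, and $\Pi$, so it can be pushed into $\partial W^{j+1}$. Since $2(j+1)<n-1$, the spheres $\Sigma_h$ then bound disjoint small embedded discs in $\partial W^{j+1}$.

Along each disc introduce a cancelling pair of handles of indices $j+1$ and $j+2$, the first one attached along $\Sigma_h$. This first handle cancels $h$, by a diffeomorphism supported near the union of the two. Move the old $(j+2)$-handles off the new ones. We have replaced each $j$-handle by a $(j+2)$-handle, keeping $\Pi$ fixed.

The procedure for $j=0,1,2$ consists of a number of rounds bounded in terms of $n$. In each round, points move along small rays or within pairwise disjoint small sets. Therefore rays and handles remain small.
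\end{proof}

The disjoint discs property is used only in the following lemma. The idea of stretching a space over a fin is taken from \cite{BFM}.

\begin{lemma}\label{fin}
Let $B$ be a polyhedron of dimension at most $2$. Every map $B\to X$ can be approximated by an embedding $B\subset X$ with the following property. Put
\[
Z=(X\times\{0\})\cup(B\times I)\subset X\times I .
\]
Let $\hat f$ be a map from a neighbourhood of $Z$ in $X\times I$ to a compact manifold $W$, such that $\hat f|_Z$ is $\delta$-soft. Then there is a function $t:X\to I$, with graph in that neighbourhood, such that $x\mapsto\hat f(x,t(x))$ is $2\delta$-soft.
\end{lemma}

\begin{proof}
Consider the maps $B\sqcup\bigsqcup_iA_i\to X$ which lie in a given open ball around the given map on $B$, and in the open ball of radius $1/i$ around $\beta_i$ on $A_i$. They form a Baire space in the product topology. For two disjoint simplices of an iterated barycentric subdivision, the maps which give them disjoint images form an open set. It is dense by the disjoint discs property and (S3). So a generic map is injective. This gives the embedding of $B$, and maps $\beta_i':A_i\to X\setminus B$ with $|\beta_i'-\beta_i|<1/i$.

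Let $b={\rm dist}(\cdot,B)$. For every $r>0$ there is $r'\in(0,r/4)$ such that, for $j=0,1$:
\begin{itemize}
\item[(a)] every $j$-sphere in $\{b\le r'\}$ can be deformed into $B$ with tracks of diameter less than $r/4$;
\item[(b)] every $(j+1)$-disc with boundary in $\{b\ge r\}$ can be replaced by a disc with the same boundary which lies in $\{b\ge r'\}$ and in the $r/2$-neighbourhood of the first disc.
\end{itemize}
Property (a) follows from (S3), because $B$ is a neighbourhood retract of $X$. For (b), fix $i$ large in terms of $r$. By Lemma \ref{nerve}(ii), every disc is close to a disc in the compact set $\beta_i'(A_i)$, which misses $B$. Join the two boundaries by (S3).

Let $m$ be a positive integer. Since $X\setminus B$ is dense, there is $r_0\in(0,1/m)$ such that $\{b\ge r_0\}$ is $1/m$-dense. Put $r_{l+1}=r_l'$. Let $t_m$ be the continuous, piecewise affine, nonincreasing function of $b$ which equals $l/m$ at $b=r_l$ for $0\le l\le m$, and takes values in $I$. Put $s_m(x)=(x,t_m(x))$.

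The images $s_m(X)$ converge to $Z$. Indeed, they lie within $r_0$ of $Z$, and $t_m$ vanishes on a $1/m$-dense set. Moreover each point of $B$ is joined to that set by a short path, on which $t_m$ takes all values.

We claim that $X$, with the control maps $s_m$, is finely simply connected. Take small $j$-spheres, $j\le1$. Their diameters in $X$ tend to zero, and on them $l/m\le t_m\le l'/m$ for integers $0\le l\le l'\le m$ with $(l'-l)/m\to0$. If $l=0$, fill the sphere by any disc of small diameter. If $l\ge1$, use (a) and the local contractibility of $B$ to fill it by a disc of small diameter in $\{b<r_{l-1}/2\}$. If $l'<m$, apply (b) with $r=r_{l'}$ to this disc. On the resulting disc $(l-1)/m\le t_m\le(l'+1)/m$, which proves the claim.

Now take any sequence of lifting problems $\alpha:P\to W$, $\gamma:Q\to X$ with $\hat fs_m\gamma=\alpha|_Q$. The space $Z$ is $\LC$, since small spheres near $X\times\{0\}$ can be pushed down into it. By Lemma \ref{lift}, $s_m\gamma$ is $o(1)$-close to a map $\gamma':Q\to Z$. By (S3), $\hat f\gamma'$ extends to a map $o(1)$-close to $\alpha$. So $\gamma'$ has an extension $\bar\gamma':P\to Z$ with $\hat f\bar\gamma'$ within $\delta+o(1)$ of $\alpha$. By the claim and Lemma \ref{lift}, $\gamma$ has an extension $\bar\gamma$ with $s_m\bar\gamma$ within $o(1)$ of $\bar\gamma'$. Hence $\hat fs_m$ is $2\delta$-soft for large $m$.
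\end{proof}

\begin{proposition}\label{improve}
Let $W_i$ be compact $n$-manifolds with control maps $c_i$, and let $f_i:X\to W_i$ be finely $2$-connected. Then for large $i$ there are $\UV$ maps $f_i':X\to W_i$ with ${\rm dist}(c_if_i',c_if_i)\to0$ uniformly.
\end{proposition}

\begin{proof}
Fix distances on the $W_i$, and let $\delta_i>0$ be arbitrary. In Steps 1--3 we prove the statement with `$20\delta_i$-soft' in place of `$\UV$'. We omit the index $i$.

\emph{Step 1: the skeleton.} By Lemma \ref{nerve}, for every $\eta>0$ there is an $\eta$-soft map $\beta:A\to X$ from a polyhedron of dimension at most $2$. Choose $\eta$, depending on $i$, so small that:
\begin{itemize}
\item[--] the homotopies in (S3) between $3\eta$-close maps from graphs to $X$ have tracks with $f$-images of diameter less than $\delta$;
\item[--] $f$ takes $\eta$-close maps to maps which are homotopic in $W$, relative to their coincidence set, with tracks whose $c$-images have diameter less than $1/i$.
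\end{itemize}
By the second condition, the sequence $f\beta$ is finely 2-connected: solve a lifting problem in $X$ and then lift the solution approximately to $A$. The same holds for sufficiently close piecewise linear embeddings $A\subset{\rm int}\,W$ approximating $f\beta$. Lemma \ref{trade} gives $R\supset A$. Let $\pi:R\to A$ be the retraction along the rays, and let $q:\partial R\times I\to R$ be the quotient map, with $q(\cdot,0)=\pi|_{\partial R}$.

\emph{Step 2: spreading $R$ over $W$.} Suppose that $p:W_1\to W_2$ is a surjection of compact $n$-manifolds, injective over the complement of a subpolyhedron $S$ of codimension at least $3$, with $p^{-1}(S)\subset\partial W_1$. Then $p$ is $\UV$. Indeed, in a lifting problem we push $\gamma$ off $\partial W_1$ by (S2), move $\alpha$ off $S$ by general position, and apply $p^{-1}$.

This shows that $q$ is $\UV$. Projecting lifts to $\partial R$, we see that $\pi|_{\partial R}:\partial R\to A$ is $\UV$ as well. The observation also applies to each handle of $W$ on $R$. Namely, identify the manifold to which the handle is attached with the complement of a tube around the cocore, and collapse the boundary of the tube radially onto the cocore. This map is the inclusion away from the handle. Composing these maps, one index at a time, we obtain a $\UV$ map $e:R\to W$ which fixes $A$ and moves the $c$-images of points by $o(1)$.

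Let $B$ be the $2$-skeleton of a fine triangulation of $\partial R$. By cellular approximation, the inclusions $B\subset\partial R$ and $B\times I\subset\partial R\times I$ are as soft as we wish. So by (S1) we can arrange that
\[
H:=eq|_{B\times I}:B\times I\to W\ \text{ is $\delta$-soft},\qquad
\beta\pi|_B:B\to X\ \text{ is $2\eta$-soft}.
\]
The tracks of $H$ are small.

\emph{Step 3: stretching $X$ along $H$.} Approximate $\beta\pi|_B$ by an embedding $B\subset X$ as in Lemma \ref{fin}, so closely that it is $3\eta$-soft. The maps $f|_B$ and $H(\cdot,0)$ differ only by the errors of our two approximations, which are arbitrarily small. Since $W$ is an absolute neighbourhood retract, we can change $f$ by less than $\delta$, and $cf$ by less than $1/i$, so that $f|_B=H(\cdot,0)$. Then $f$ and $H$ define a map $\hat f:Z\to W$.

We claim that $\hat f$ is $10\delta$-soft. Let $\gamma=(\gamma_1,\gamma_2):Q\to Z$, where $Q$ is a graph. Deform $\gamma_2$ to $\max\{\gamma_2-\tau,0\}$ with $\tau>0$ arbitrarily small. Then $Q$ is a union of subpolyhedra $Q'$ and $Q''$ which are mapped into $B\times I$ and $X\times\{0\}$ respectively. Since $B\subset X$ is $3\eta$-soft, the choice of $\eta$ allows us to deform $\gamma|_{Q''}$ into $B$, rel $Q'\cap Q''$, with tracks whose $\hat f$-images have diameter less than $3\delta$. Now $\gamma$ lies in $B\times I$, and the claim follows from (S2) and the softness of $H$.

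Extend $\hat f$ to a neighbourhood of $Z$. As the tracks of $H$ are small, we can choose the neighbourhood so that $c\hat f(x,t)$ is within $o(1)$ of $cf(x)$ on it. Lemma \ref{fin} gives the required $20\delta$-soft map.

\emph{Step 4: iteration.} Fix one compact manifold $W$, with the identity as control map. A sequence of $\delta_l$-soft maps $X\to W$ with $\delta_l\to0$ is finely $2$-connected, because $W$ is uniformly locally contractible. So Steps 1--3 imply the following: for every $\eps>0$ there is $\delta>0$ such that each $\delta$-soft map $X\to W$ is $\eps$-close to a $\delta'$-soft map, for every $\delta'>0$. Apply this successively with $\eps,\eps/2,\eps/4,\dots$, letting $\delta'\to0$. The maps converge, and the limit is $\UV$ by (S3). Thus every sufficiently soft map $X\to W$ is $2\eps$-close to a $\UV$ map. The proposition follows by choosing each $\delta_i$ small enough for $W_i$.
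\end{proof}

We can now make the fibres of a $\UV$ map small, at the cost of removing small handles of index at least three from its target.

\begin{proposition}\label{step}
Let $W$ be a compact $n$-manifold with any compatible distance, let $f:X\to W$ be $\UV$, and let $\eps>0$. Then there are a compact $n$-manifold $R\subset W$ and a $\UV$ map $f':X\to R$ such that:
\begin{itemize}
\item[(i)] $W$ is obtained from $R$ by attaching handles of index at least $3$ and diameter less than $\eps$;
\item[(ii)] $f'$ is $\eps$-close to $f$, and its fibres have diameter less than $\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $P_i,c_i,\kappa_i$ from Lemma \ref{nerve}, and extend $f$ to a neighbourhood of $X$ in $E_0$. We have $n\ge2\dim P_i+1$ and $\dim P_i\le n-4$. So for large $i$ there are piecewise linear embeddings $P_i\subset{\rm int}\,W$ within $1/i$ of $fc_i$. Regarded as maps into $W$, the $\kappa_i$ converge to $f$.

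These embeddings are finely $2$-connected for the control ${\rm id}_W$. For $j=0$ this follows from the surjectivity of $f$. For $j=1,2$, consider $(j-1)$-spheres in $P_i$ which are small in $W$. By Lemma \ref{nerve}(i) they can be deformed in $P_i$, with small tracks, to spheres $\kappa_i\gamma_i$, where $f\gamma_i$ is small. As $f$ is $\UV$, the $\gamma_i$ bound discs with small $f$-images. Hence the original spheres bound discs in $P_i$ which are small in $W$. Two small discs in $W$ with the same boundary are joined by a small homotopy rel boundary, so the assertion follows.

Lemma \ref{trade} gives manifolds $R_i$ satisfying (i) for large $i$, with retractions $\pi_i:R_i\to P_i$ along rays which are small in $W$. Now give $R_i$ the control map $c_i\pi_i:R_i\to E_0$. By Lemma \ref{nerve}(iii), the maps $\kappa_i:X\to R_i$ are finely $2$-connected for this control. Proposition \ref{improve} gives $\UV$ maps $f_i':X\to R_i$ with $c_i\pi_if_i'\to{\rm id}_X$. So the diameters of their fibres tend to zero. Moreover, each of the maps
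\[
f_i',\qquad \pi_if_i',\qquad fc_i\pi_if_i',\qquad f
\]
is $o(1)$-close in $W$ to the next. This proves (ii) for large $i$.
\end{proof}

\section{Topology of Ricci limit spaces}

We first prove a quantitative form of the main result.

\begin{theorem}\label{th-main}
Let $X$ be a compact, connected, finite dimensional, metrizable $\LC$ space with the disjoint discs property. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge\max\{2\dim X+1,8\}$ with $\Ric>Kg$, and assume that there is a $2$-connected map $X\to M$. Then for every $N>n$ there are a distance $\d$, inducing the topology of $X$, and a measure $\mm$ such that $(X,\d,\mm)$
\begin{itemize}
\item[(1)] is an $\rcdkn$ space of essential dimension $n$;
\item[(2)] is an mGH limit of closed $(n+2)$-manifolds with $\Ric>K$;
\item[(3)] lies in any prescribed mGH neighbourhood of $(M,\d_g,{\rm vol}_g)$.
\end{itemize}
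\end{theorem}

\begin{proof}
We may assume $N\le n+2$. Put $(W_0,g_0,V_0)=(M,g,0)$. Proposition \ref{improve}, with control in a point, gives a $\UV$ map $f_0:X\to W_0$.

Suppose that we have an admissible manifold $(W_i,g_i,V_i)$ with $W_i\subset M$, and a $\UV$ map $f_i:X\to W_i$. Let $\eps_i>0$. Apply Proposition \ref{step}, with the distance $\d_0$ of $M$ and a small $\eps$. Then remove the handles one at a time by Theorem \ref{th-drill}, in order of decreasing index. For handles of the same index we use disjoint neighbourhoods of diameter less than $\eps$, so the composite embedding $e:R\to W_i$ moves points by less than $n\eps$. Put $W_{i+1}=e(R)$ and $f_{i+1}=ef'$. In this way we can arrange that:
\begin{itemize}
\item[--] $(W_{i+1},g_{i+1},V_{i+1})$ is admissible and $\eps_i$-close to $(W_i,g_i,V_i)$;
\item[--] $f_{i+1}:X\to W_{i+1}$ is $\UV$, its fibres have diameter less than $1/(i+1)$, and $\d_0(f_{i+1},f_i)\le\eps_i$.
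\end{itemize}
For $i\ge1$, compactness gives $\theta_i\in(0,1/i)$ such that, for $x,x'\in X$ and $p,p'\in W_i$,
\[
|x-x'|\ge\tfrac1i\ \Rightarrow\ \d_0(f_i(x),f_i(x'))\ge3\theta_i,\qquad
\d_0(p,p')\ge\tfrac1i\ \Rightarrow\ \d_i(p,p')\ge2\theta_i .
\]
Since $\theta_i$ is known before $\eps_i$ is chosen, we can require $\sum_{j\ge i}\eps_j\le\theta_i$ for all $i\ge0$, where $\theta_0>0$ is as small as we wish.

The maps $f_i$ converge uniformly to a map $f$ with $\d_0(f,f_i)\le\theta_i$. By the first implication, $f$ is injective. Since $f_i(X)=W_i$, its image is $W_\infty:=\bigcap_iW_i$. So $f$ is a homeomorphism from $X$ onto $W_\infty$.

On $W_\infty$ the distances $\d_i$ converge uniformly to a continuous pseudo-distance $\d$, with $|\d-\d_i|\le\theta_i$. By the second implication $\d$ is a distance, and by compactness it induces the topology of $W_\infty$. Downward induction on $i$ shows that $W_l$ is $2\sum_{i\le j<l}\eps_j$-dense in $(W_i,\d_i)$ for $l>i$. Hence $W_\infty$ is $2\theta_i$-dense in $(W_i,\d_i)$. The measures $\mm_i$ converge in total variation to a nonzero measure $\mm$ concentrated on $W_\infty$. Therefore
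\[
(W_i,\d_i,\mm_i)\longrightarrow(W_\infty,\d,\mm)\qquad\text{in the mGH sense.}
\]
The limit measure has full support by the Bishop-Gromov inequality.

By Proposition \ref{known}(b) and (c), the limit is an $\rcdkn$ space of essential dimension at most $n$. Lemma \ref{close} and a diagonal argument give (2). Property (3) holds for small $\theta_0$. Finally, lower semicontinuity of the essential dimension at $M$ shows that the essential dimension is at least $n$ for small $\theta_0$.
\end{proof}

\begin{theorem}\label{th-class}
For a nonempty compact metrizable space $X$ with the disjoint discs property, the following are equivalent:
\begin{itemize}
\item[(1)] $X$ is homeomorphic to a Ricci limit space;
\item[(2)] $X$ is homeomorphic to an $\rcdkn$ space for some $K\in\R$ and $N<\infty$;
\item[(3)] $X$ is connected, finite dimensional and $\LC$.
\end{itemize}
In this case every integer $n\ge\max\{2\dim X+1,8\}$ is the essential dimension of a Ricci limit space homeomorphic to $X$. Moreover, (1) or (2) holds with a positive lower Ricci bound if and only if $\pi_1(X)$ is finite.
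\end{theorem}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$, and the finiteness of $\pi_1(X)$ when $K>0$, follow from Proposition \ref{known}.

Assume (3). By Lemma \ref{nerve}(iii) there is a $2$-connected map from $X$ to a polyhedron $P$ of dimension at most $\max\{\dim X,3\}$. Embed $P$ in $\R^n$, and let $M$ be the double of a smooth regular neighbourhood. It is obtained from that neighbourhood by attaching handles of index at least $n-\dim P\ge4$. So the composite $X\to M$ is $2$-connected, and Theorem \ref{th-main} applies to any metric on $M$, with a suitable $K$.

If $\pi=\pi_1(X)$ is finite, embed it in a unitary group $U(a)$. It acts freely and isometrically on the normal homogeneous Stiefel manifold $U(b)/U(b-a)$. For $b>a$ this manifold is $2(b-a)$-connected, and it has positive Ricci curvature \cite{Na}. Let $M$ be the quotient by $\pi$. For large $b$, obstruction theory gives a map $P\to M$ which is bijective on $\pi_1$. It is $2$-connected since $\pi_2(M)=0$. So Theorem \ref{th-main} applies with some $K>0$.
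\end{proof}

\begin{corollary}
Let $Y$ be a nonempty compact metrizable space. Then $Y\times[0,1]^5$ is homeomorphic to a Ricci limit space if and only if $Y$ is connected, finite dimensional and $\LC$. In particular, the product of any compact $\rcdkn$ space with $[0,1]^5$ is homeomorphic to a Ricci limit space, and the two classes have the same homotopy types.
\end{corollary}

\begin{proof}
The product has the disjoint discs property, by general position in $[0,1]^5$. It satisfies condition (3) of Theorem \ref{th-class} if and only if $Y$ does.
\end{proof}

\begin{corollary}
\begin{itemize}
\item[(1)] Every closed connected topological manifold of dimension at least $5$ is homeomorphic to a Ricci limit space.
\item[(2)] Let $X$ be the sphere $S^k$ with $k\ge5$, or the universal Menger compactum $\mu^k$ with $k\ge2$. For all $n\ge\max\{2k+1,8\}$, $K<n-1$ and $N>n$, the space $X$ carries $\rcdkn$ structures of essential dimension $n$ which are Ricci limits and are arbitrarily mGH close to the unit sphere $S^n$.
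\end{itemize}
\end{corollary}

\begin{proof}
Topological manifolds of dimension at least $5$ are $\LC$ and have the disjoint discs property. For $k\ge2$ the space $\mu^k$ is $k$-dimensional, simply connected and $\LC$, and it has the disjoint discs property \cite{B}. So (1) follows from Theorem \ref{th-class}. For (2), apply Theorem \ref{th-main} to a constant map $X\to S^n$.
\end{proof}

Statement (2) fails for $N=n$, since then the space would contain an open subset homeomorphic to $\R^n$ \cite{BGHZ,KM}. So the condition $N>n$ in Theorem \ref{th-main} is sharp.

\end{document}
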